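\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\Om}{\Omega}
\newcommand{\ZR}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\bx}{\mathbf x}
\newcommand{\bz}{\mathbf z}
\newcommand{\bw}{\mathbf w}
\newcommand{\br}{\mathbf r}
\newcommand{\Id}{\mathbf 1}

\begin{document}

\title{Furstenberg and tangency estimates for plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
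We prove the circular Furstenberg conjecture of Green, Harris, Ou, Ren and Tammen, together with its analogue for families of plane curves with any number of parameters.
We also find the sharp exponent for the number of broad tangency rectangles of any order.
In the case of ordinary tangency, this is a sharp estimate for the overlap of regulus strips that requires no spacing condition.
\end{abstract}

\maketitle

\section{Introduction}

Let $0<u\leq1$ and $0\leq v\leq3$. A set $F\subset\ZR^2$ is a circular $(u,v)$-Furstenberg set if there is a nonempty family of circles, of dimension at least $v$ in the space of centers and radii, each of which meets $F$ in a set of dimension at least $u$.
Green, Harris, Ou, Ren and Tammen \cite{GHORT} proposed the following lower bound (see also \cite{Xie}).

\begin{conjecture}
\label{conj}
Every circular $(u,v)$-Furstenberg set $F$ satisfies
\begin{equation}
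    \dim F\geq\min\Big\{u+v,\ \frac{5u+v}{3},\ u+1\Big\}.
\end{equation}
\end{conjecture}

\noindent The middle term is the fractal counterpart of the classical bound $m^{3/5}n^{4/5}$ for incidences between $m$ points and $n$ circles.

\smallskip

Liu \cite{Liu} proved that $\dim F\geq u+v/3$.
F\"assler, Liu and Orponen \cite{FLO} proved Conjecture \ref{conj} for $v\leq u$, and Zahl \cite{Zahl} extended their theorem to families with more parameters.
After partial results in \cite{GHORT}, Xie \cite{Xie} recently settled the range $v\geq3-2u$.
This leaves the range $u<v<3-2u$, where the middle term is the smallest.
For lines, the sharp bound is due to Ren and Wang \cite{RW}, building on Orponen and Shmerkin \cite{OS}, and it was extended to two-parameter families of curves in \cite{OPY}.
For related recent work on families of planes in $\ZR^d$, see \cite{OS26,CSWZ}.

\smallskip

Conjecture \ref{conj} is tied to the regulus strips that arose in the Kakeya problem.
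In suitable coordinates on the first Heisenberg group, a generic horizontal line is a curve $(t,f'(t),f(t))$ with $f$ a quadratic polynomial.
A regulus strip is its $\de^{1/2}$-neighborhood in the Kor\'anyi metric, so two strips meet when two parabolas are tangent up to an error $\de$.
Wu \cite{Wu} showed that regulus strips obeying a two-dimensional ball condition are essentially disjoint, by identifying their cross-sections with wave packets for the cone and applying decoupling.
The same wave packets drive the argument in \cite{Xie}.
The Kakeya problem in $\ZR^3$, which motivated \cite{Wu}, has since been solved \cite{WZ} (see \cite{OAI} for the maximal function).
These advances leave two questions: what happens when each curve only carries a set of dimension $u<1$, and what happens when the curves obey no spacing condition.

\smallskip

In this paper, we treat both questions by following the entropy of a configuration through wave packets of all shapes at once.

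\begin{definition}
\label{def-transversal}
Let $k\geq2$. A bounded set $\cF\subset C^k([0,1])$ is {\bf $k$-transversal} if there is a constant $C$ such that
\begin{equation}
\label{transversal}
    \|f-\tilde f\|_{C^k}\leq C\sum_{i=0}^{k-1}|f^{(i)}(t)-\tilde f^{(i)}(t)|
    \qquad\text{for all } f,\tilde f\in\cF,\ t\in[0,1].
\end{equation}
\end{definition}

With the $C^k$ metric, such a family is bi-Lipschitz equivalent to a subset of $\ZR^k$.
Bounded sets of polynomials of degree less than $k$ are examples.
Put
\begin{equation}
    g_k(u,v)=\min\Big\{v,\ \frac{v+(k-1)u}{k},\ 1\Big\}.
\end{equation}
Our main result is the following.

\begin{theorem}
\label{main}
Let $\cF$ be a nonempty $k$-transversal family with $\dim\cF\geq v$, and let $0<u\leq1$.
Suppose $F\subset\ZR^2$ meets the graph of every $f\in\cF$ in a set of dimension at least $u$. Then
\begin{equation}
    \dim F\geq u+g_k(u,v).
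\end{equation}
\end{theorem}

The case $k=2$ is the theorem of \cite{RW,OPY}. We use the theorem for lines as an input and do not reprove it.

\begin{corollary}
Conjecture \ref{conj} is true.
\end{corollary}

\begin{proof}
After a rotation by a multiple of $\pi/2$, a short arc of a circle is the graph of $f_z(t)=z_2+(z_3^2-(t-z_1)^2)^{1/2}$.
The map $z\mapsto(f_z,f_z',f_z'')(t)$ has invertible derivative.
Hence every circle is covered by arcs from a fixed countable list of families $\{f_z|_I:z\in B\}$, with $B$ a ball and $I$ an interval, each of which is $3$-transversal after rescaling $I$ and is parameterized by $z$ in a bi-Lipschitz way.
Given $\e>0$, each of our circles has such an arc meeting $F$ in dimension at least $u-\e$.
By countable stability, one family on the list contains a set of these arcs of dimension at least $v-\e$.
Apply Theorem \ref{main} with $k=3$ and let $\e\to0$.
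\end{proof}

The proof also gives an exceptional set estimate for restricted projections.

\begin{corollary}
\label{cor-proj}
Let $\omega\in C^k([0,1],\ZR^k)$ satisfy $\det(\omega,\omega',\dots,\omega^{(k-1)})\neq0$ everywhere.
If $A\subset\ZR^k$ is Borel and $0<s\leq\min\{\dim A,1\}$, then
\begin{equation}
\label{exceptional}
    \dim\{t:\dim(A\cdot\omega(t))<s\}\leq\max\Big\{0,\ \frac{ks-\dim A}{k-1}\Big\}.
\end{equation}
\end{corollary}

When $k=3$, \eqref{exceptional} implies both the bound $s$ of \cite{PYZ} and the bound $\max\{0,1+(s-\dim A)/2\}$ of \cite{GGM}.

\medskip

Finally, we turn to tangencies.

\begin{definition}
Let $l\geq1$ and let $\de^{1/l}$ be dyadic.
A {\bf $(\de,l)$-rectangle} is a product $R=I\times J_0\times\dots\times J_{l-1}$ of dyadic intervals, where $I=[t_R,t_R+\de^{1/l})\subset[0,1]$ and $|J_i|=\de^{1-i/l}$.
A function $f$ is {\bf tangent} to $R$ if $f^{(i)}(t_R)\in J_i$ for $0\leq i<l$.
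\end{definition}

Thus the graphs tangent to $R$ stay within $O(\de)$ of one another over $I$.

\begin{theorem}
\label{tangency}
Let $l\geq1$, let $\cF$ be a bounded subset of $C^\infty([0,1])$, and let $\e,\kappa>0$.
There is $\eta>0$ such that the following holds for small $\de$.
Let $P\subset\cF$ be finite and let $\cR$ be a set of $(\de,l)$-rectangles.
Suppose that for each $R\in\cR$ there is a set $P(R)\subset P$ of at least $\mu\geq1$ functions tangent to $R$, and that
\begin{equation}
\label{broad}
    \#\{f\in P(R):f^{(l)}(t_R)\in J\}\leq\de^{-\eta}|J|^\kappa\,\#P(R)
\end{equation}
for all intervals $J$ with $|J|\geq\de^{1/l}$. Then
\begin{equation}
\label{tangency-esti}
    \#\cR\leq\de^{-\e}\Big(\frac{\#P}{\mu}\Big)^{1+\frac{2}{l(l+1)}}.
\end{equation}
\end{theorem}

The exponent is sharp.
If $P$ is a $\de$-net in the unit ball of polynomials of degree at most $l$, we may take $\#P/\mu\sim\de^{-(l+1)/2}$ and $\#\cR\sim\de^{-1/l-(l+1)/2}$.

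Under a similar broadness hypothesis, Zahl \cite{Zahl} obtained the exponent $1+1/l$.
For $l=2$, Wolff \cite{Wolff} obtained $3/2$ for bipartite families of circles, and Maldague and Ortiz \cite{MO} obtained $4/3$ for well-spaced circles.
On the discrete side, Chan and Zheng \cite{CZ} recently obtained the exponent $13/9$ for cutting circles into pseudo-segments.
In the language of \cite{Wu}, the case $l=2$ of Theorem \ref{tangency} says that any $N$ regulus strips have $\lessapprox(N/\mu)^{4/3}$ disjoint Kor\'anyi $\de^{1/2}$-balls that meet $\mu$ strips with non-concentrated directions.

\smallskip

We encode a configuration by a Lipschitz function that records its entropy at every scale.
This idea comes from \cite{KS,OS}, and a version in several variables was used for point-line pairs by Cohen, Pohoata and Zakharov \cite{CPZ}.
The new point is that the derivatives of this function describe a system of particles that can only slow down.
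The Ren--Wang theorem becomes a pointwise constraint on the particles, and both theorems follow by counting them.
The count in Proposition \ref{count} follows a classical method for the density of sumsets, which goes back to Besicovitch \cite{Bes}.

\medskip

{\bf Notations:} Dimension means Hausdorff dimension, and $a_+=\max\{a,0\}$.
The constants in $\lesssim$, $\sim$ and $O(\cdot)$ never depend on $\de$, and $\lessapprox$ allows a further factor $C_\e\de^{-\e}$ for each $\e>0$.
Shannon entropy is denoted by $H$.
Vectors are compared coordinatewise, and $\vee$ is their coordinatewise maximum.

\bigskip

\section{Proof of Theorem \ref{main}}
\label{sec-main}

Fix a $k$-transversal family $\cF$.
From now on $\de$ runs through a sequence tending to $0$, and $o(1)$ refers to this limit.
A {\bf $(\de,s)$-set} is a $\de$-separated set that has at least $\de^{-s+o(1)}$ elements, and has $\lesssim(r/\de)^s$ elements in each ball of radius $r\geq\de$.
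We will deduce Theorem \ref{main} from the following statement.

\begin{theorem}
\label{discrete}
Let $0<u\leq1$ and $0<v\leq k$.
Let $P\subset\cF$ be a $(\de,v)$-set, and for each $f\in P$ let $T(f)\subset[0,1)$ be a $(\de,u)$-set, with bounds uniform in $f$.
Then at least $\de^{-u-g_k(u,v)+o(1)}$ squares of side $\de$ are needed to cover
$\{(t,f(t)):f\in P,\ t\in T(f)\}$.
\end{theorem}

Our only deep input is the discretized Furstenberg estimate for lines.
Call a set $(\rho,s,C)$-Frostman if it carries a probability measure that gives mass at most $Cr^s$ to each ball of radius $r\geq\rho$.
By dyadic pigeonholing, this agrees with the usual notion for counting measure, up to passing to a subset and a logarithmic loss.

\begin{theorem}[Ren--Wang \cite{RW}]
\label{RW}
Given $0<u\leq1$, $0<v\leq2$ and $\e>0$, there is $\e_1>0$ such that the following holds for small $\rho$.
Let $L\subset[-1,1]^2$ be $(\rho,v,\rho^{-\e_1})$-Frostman, and for each $(\alpha,\beta)\in L$ let $\Theta(\alpha,\beta)\subset[0,1]$ be $(\rho,u,\rho^{-\e_1})$-Frostman.
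Then at least $\rho^{-u-g_2(u,v)+\e}$ squares of side $\rho$ are needed to cover
$\{(\theta,\alpha+\beta\theta):(\alpha,\beta)\in L,\ \theta\in\Theta(\alpha,\beta)\}$.
\end{theorem}

\medskip

We begin with the wave packets.
Write points of $\ZR^{k+1}$ as $\bx=(a_0,\dots,a_{k-1};\tau)$, and number the coordinates from $0$ to $k$, with unit vectors $e_0,\dots,e_k$.
Let
\begin{equation}
    \Om=\{\bx:0\leq a_i-a_{i+1}\leq\tau\text{ for }0\leq i\leq k-2\}.
\end{equation}
This is a convex cone, and it is closed under $\vee$.
It is also preserved by {\bf clipping}, that is, by replacing each coordinate with the nearest point of $[0,1]$.

\begin{definition}
A {\bf configuration} is a finite multiset $X$ of pairs $(f,t)\in\cF\times[0,1)$, equipped with the uniform probability measure.
For $\bx\in\Om\cap[0,1]^{k+1}$, define a partition $Q_\bx$ of $X$ into {\bf $\bx$-cells} as follows.
The cell of $(f,t)$ is specified by the dyadic interval $I\ni t$ of length in $(\de^\tau/2,\de^\tau]$ and, for each $i<k$, by the dyadic interval of length in $(\de^{a_i}/2,\de^{a_i}]$ that contains $f^{(i)}(t_I)$.
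Here $t_I$ is the left endpoint of $I$.
For any other $\bx\in\Om$, we clip $\bx$ first.
\end{definition}

The choice of the point $t_I$ is immaterial.
Indeed, let $\bx\in\Om$, let $h$ be a difference of two elements of $\cF$, and suppose $|h^{(i)}(t)|\lesssim\de^{a_i}$ for all $i<k$.
Then $\|h\|_{C^k}\lesssim\de^{a_{k-1}}$ by \eqref{transversal}.
If $|t'-t|\lesssim\de^\tau$, Taylor's formula gives
\begin{equation}
\label{taylor}
    |h^{(i)}(t')|\lesssim\sum_{j=i}^{k-1}\de^{a_j+(j-i)\tau}+\de^{a_{k-1}+(k-i)\tau}\lesssim\de^{a_i}.
\end{equation}
This has three consequences for $\bx,\bx'\in\Om$.
\begin{enumerate}
    \item[(Q1)] If $\bx\leq\bx'$, the $\bx'$-cells that meet a given $\bx$-cell are together contained in $O(1)$ $\bx$-cells.
    \item[(Q2)] If $\bx\leq\bx'$, an $\bx$-cell meets $\lesssim\de^{-|\bx'-\bx|_1}$ $\bx'$-cells.
    \item[(Q3)] The intersection of an $\bx$-cell and an $\bx'$-cell meets $O(1)$ $(\bx\vee\bx')$-cells.
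\end{enumerate}

\begin{lemma}
\label{limit}
Suppose we are given a nonempty configuration $X$ for each $\de$.
After passing to a subsequence and replacing $X$ by a subset of size $\de^{o(1)}\#X$, the limit
$E(\bx)=\lim H(Q_\bx)/\log(1/\de)$ exists for all $\bx\in\Om$, and the following hold.
\begin{enumerate}
    \item If $\bx$ is rational, every nonempty $\bx$-cell has $\de^{E(\bx)+o(1)}\#X$ elements.
    \item If $\bx\leq\bx'$, then $0\leq E(\bx')-E(\bx)\leq|\bx'-\bx|_1$.
    \item If $\bz,\bx,\bx'\in\Om$ and $\bz\leq\bx,\bx'$, then
    \begin{equation}
    \label{submodular}
        E(\bx\vee\bx')+E(\bz)\leq E(\bx)+E(\bx').
    \end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the partitions given by the first $M$ rational points of $\Om$.
Each has $O(\de^{-k-1})$ cells.
Discard the cells with fewer than $\de^{k+2}\#X$ elements and pigeonhole the sizes of the others.
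We get numbers $s_1,\dots,s_M$ and a set $X_1\subset X$ of size at least $\#X/K$, with $K=O_M(|\log\de|^M)$, such that the cell of the $i$th partition containing any element of $X_1$ has size in $[s_i,2s_i)$.
There are at most $\#X/s_i$ such cells.
Now repeatedly delete from $X_1$ any cell of the $i$th partition, for any $i$, that has fewer than $s_i/(2MK)$ remaining elements.
This deletes at most half of $X_1$.
Let $M\to\infty$ so slowly that $MK=\de^{-o(1)}$.
A diagonal argument gives the limit at rational points, and (1).

Properties (Q1) and (Q2) give (2) for the normalized entropies, up to $o(1)$.
Since $\Om$ is closed under $\vee$, they are Lipschitz up to $o(1)$, so the limit exists everywhere.
Part (3) follows from (Q1), (Q3) and the submodularity of entropy.
\end{proof}

We will study $E$ along the half-plane in $\Om$ given by
\begin{equation}
    p(y,\tau)=(y,\ y-\tau,\ \dots,\ y-(k-1)\tau;\ \tau),\qquad y\in\ZR,\ \tau\geq0.
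\end{equation}
A $p(y,\tau)$-cell corresponds to a curved rectangle in the plane of thickness $\de^y$ and length $\de^\tau$.
Set
\begin{equation}
    \Phi(y,\tau)=E(p(y,\tau)),\qquad\si(\tau)=E(1,\dots,1;\tau)-E(1,\dots,1;0).
\end{equation}
Then $\Phi(y,0)$ is the entropy of the curve at scale $\de^y$, and $\Phi(1,1)$ is the entropy of the point $(t,f(t))$ at scale $\de$.
The function $\si(\tau)$ is the entropy of $t$ at scale $\de^\tau$ given the curve, and $0\leq\si'\leq1$.

The half-plane lies on the boundary of $\Om$ and has measure zero, so Rademacher's theorem does not apply on it.
The next lemma is a substitute. Let
\[
    \Gamma=\{\bw\in\ZR^{k+1}:w_i-w_{i+1}\leq w_k\text{ for }0\leq i\leq k-2\},
\]
which is the tangent cone of $\Om$ at $p(y,\tau)$ when $\tau>0$.

\begin{lemma}
\label{trace}
There are measurable functions $n_0,\dots,n_k:\ZR\times(0,\infty)\to[0,1]$ such that, for each $\bw\in\Gamma$,
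\begin{equation}
\label{linear}
    \frac{E(p(y,\tau)+\eta\bw)-E(p(y,\tau))}{\eta}\longrightarrow\sum_{j=0}^kw_jn_j(y,\tau)
    \qquad\text{in $L^1_{\rm loc}$ as $\eta\downarrow0$}.
\end{equation}
Almost everywhere, $n_k(y,\tau)\geq\si'(\tau)$, and $n_j(y,\tau)=0$ if $j<k$ and $y-j\tau\notin[0,1]$.
\end{lemma}

\begin{proof}
Let $\phi$ be a smooth probability density with compact support in the interior of $\Om$, and let $E^\e(\bx)=\int E(\bx+\e\bz)\phi(\bz)\,d\bz$ for $0<\e<1$.
This function is smooth on $\Om$.
By Lemma \ref{limit}, $0\leq\partial_jE^\e\leq1$, and $\partial_i\partial_jE^\e\leq0$ for $i\neq j$.
For $\bw\in\Om$, put
\[
    n_j^{\e,\bw}(y,\tau)=\partial_jE^\e(p(y,\tau)+\bw),\qquad
    r_{ij}^{\e,\bw}(y,\tau)=-\partial_i\partial_jE^\e(p(y,\tau)+\bw)\geq0\quad(i\neq j).
\]
By the chain rule, for $0\leq j<k$,
\begin{equation}
\label{transport}
    (\partial_\tau+j\partial_y)n_j^{\e,\bw}
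    =\sum_{j<i<k}(i-j)r^{\e,\bw}_{ij}-\sum_{i<j}(j-i)r^{\e,\bw}_{ij}-r^{\e,\bw}_{jk}.
\end{equation}
Because of the clipping, $n_j^{\e,\bw}(\cdot,\tau)$ and $r_{ij}^{\e,\bw}(\cdot,\tau)$ are supported in an interval of length $O(1)$ when $j<k$.
Multiply \eqref{transport} by $j+1$, sum over $j<k$, and integrate in $y$:
\[
    \frac{d}{d\tau}\int\sum_{j<k}(j+1)n_j^{\e,\bw}\,dy
    =-\int\Big(\sum_{i<j<k}(j-i)^2r^{\e,\bw}_{ij}+\sum_{j<k}(j+1)r^{\e,\bw}_{jk}\Big)\,dy.
\]
The integral on the left is nonnegative and $O(1)$. Therefore
\begin{equation}
\label{finite-loss}
    \int_0^\infty\!\!\int r_{ij}^{\e,\bw}\,dy\,d\tau\lesssim1\qquad(i\neq j),
\end{equation}
uniformly in $\e$ and $\bw$.

Let $h_j=(w_j,0)$ for $j<k$, and $h_k=(0,w_k)$.
The points $\bw$ and $p(h_j)$ of $\Om$ have the same $j$th coordinate.
Along the segment joining them, the derivative of $n_j^{\e,\,\cdot}$ only involves the $r_{ij}$ with $i\neq j$.
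Since $p$ is linear, \eqref{finite-loss} gives
\[
    \|n_j^{\e,\bw}-n_j^{\e,0}(\cdot+h_j)\|_{L^1}\lesssim|\bw|.
\]
Choose a sequence $\e\to0$ along which each $n_j^{\e,0}$ has a weak-$\ast$ limit $n_j$.
We have $E^\e(p+\bw)-E^\e(p)=\sum_jw_j\int_0^1n_j^{\e,\la\bw}d\la$, and $E^\e\to E$ uniformly. Hence
\[
    \Big\|E(p+\bw)-E(p)-\sum_jw_j\int_0^1n_j(\cdot+\la h_j)\,d\la\Big\|_{L^1}\lesssim|\bw|^2.
\]
As translation is continuous in $L^1_{\rm loc}$, this proves \eqref{linear} for $\bw\in\Om$.
Any $\bw\in\Gamma$ can be written as $\bw'-p(0,s)$ with $\bw'\in\Om$ and $s\geq0$.
Applying \eqref{linear} to $\bw'$ and to $p(0,s)$ at the base point $p(y,\tau-\eta s)$ and subtracting gives the general case.

The vanishing of $n_j$ is due to the clipping.
Finally, $\partial_yn_k^{\e,0}=-\sum_{j<k}r^{\e,0}_{jk}\leq0$, and for large $y$ the function $n_k^{\e,0}$ is a mollification of $\si'$.
So $n_k\geq\si'$.
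\end{proof}

Write $q=n_k$.
The next proposition is the only place where the geometry of incidences enters.

\begin{proposition}
\label{local}
For almost every $(y,\tau)\in(0,1)^2$ and every $1\leq j<k$,
\begin{equation}
\label{local-esti}
    n_j>0\text{ and }q>0\quad\Longrightarrow\quad n_{j-1}\geq\min\{n_j+q,\,1\}.
\end{equation}
\end{proposition}

\begin{proof}
Along some sequence $\eta\to0$, \eqref{linear} holds almost everywhere for all $\bw$ in a countable dense subset of $\Gamma$.
Since $E$ is Lipschitz, at such a point it holds uniformly for $\bw\in\Gamma\cap[0,1]^{k+1}$.
Fix such a point with $n_j,q>0$, and write $a_i=y-i\tau$.
We may assume $a_j>0$.
From now on $n_{j-1},n_j,q$ are fixed numbers.

Let $\e>0$, and let $\e_1\leq\e$ be given by Theorem \ref{RW} with $(u,v)=(q,n_{j-1}+n_j)$.
Choose $\eta<\min\{\tau,1-\tau,1-y\}$ so that the error in \eqref{linear} is less than $\e_1/10$.
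Since $E$ is continuous, we may move $y,\tau,\eta$ slightly and assume that they are rational.
Put $\rho=\de^\eta$ and
\begin{gather*}
    \bx^0=p(y,\tau)+\eta\sum_{j<i<k}e_i,\qquad
    \bx^\la=\bx^0+\la\eta(e_{j-1}+e_j)\quad(0\leq\la\leq1),\\
    \bx^\ast=\bx^0+\eta(e_{j-1}+e_k).
\end{gather*}
These points, and also $\bx^1+\la\eta e_k$, lie in $\Om$ and have the form $p(y,\tau)+\eta\bw$ with $\bw\in\Gamma\cap[0,1]^{k+1}$.
We will only use $\la$ in a fixed finite set of rationals with mesh at most $\e_1/10$.

Let $Y$ be an $\bx^0$-cell with interval $I$, and let $f_0$ be a curve that occurs in $Y$.
For $(f,t)\in Y$ put $h=f-f_0$ and
\[
    \alpha=\de^{-a_{j-1}}h^{(j-1)}(t_I),\qquad\beta=\de^{-a_j}h^{(j)}(t_I),\qquad\theta=\de^{-\tau}(t-t_I).
\]
We have $|h^{(i)}(t_I)|\lesssim\rho\de^{a_i}$ for $j<i<k$, and $\|h\|_{C^k}\lesssim\de^{a_{k-1}}$.
Since $\de^\tau\leq\rho$, Taylor's formula gives
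\begin{equation}
\label{line}
    \de^{-a_{j-1}}h^{(j-1)}(t')=\alpha+\beta\,\de^{-\tau}(t'-t_I)+O(\rho),\qquad t'\in I.
\end{equation}

We now apply Lemma \ref{limit}(1) three times.
First, the elements of $Y$ with $(\alpha,\beta)$ in a given ball of radius $\rho^\la$ lie in $O(1)$ $\bx^\la$-cells.
So they make up a fraction at most $\rho^{\la(n_{j-1}+n_j)-\e_1/2}$ of $Y$.
Second, let $Z\subset Y$ be an $\bx^1$-cell.
The elements of $Z$ with $\theta$ in a given interval of length $\rho^\la$ lie in $O(1)$ $(\bx^1+\la\eta e_k)$-cells.
So they make up a fraction at most $\rho^{\la q-\e_1/2}$ of $Z$.
On $Z$, the pair $(\alpha,\beta)$ is constant up to $O(\rho)$.
Choosing one pair from each $Z$, we obtain a family of lines that satisfies the hypotheses of Theorem \ref{RW}.
Third, by (Q1), $Y$ meets at most $\rho^{-n_{j-1}-q-\e}$ $\bx^\ast$-cells.
By \eqref{taylor} and \eqref{line}, the point $(\theta,\alpha+\beta\theta)$ is constant up to $O(\rho)$ on the part of $Y$ in each of these cells.

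Theorem \ref{RW} now gives $n_{j-1}+q+2\e\geq q+g_2(q,n_{j-1}+n_j)$.
Letting $\e\to0$,
\[
    n_{j-1}\geq\min\Big\{n_{j-1}+n_j,\ \frac{n_{j-1}+n_j+q}{2},\ 1\Big\}.
\]
The first term exceeds $n_{j-1}$, so \eqref{local-esti} follows.
\end{proof}

\medskip

Think of $y$ as position and $\tau$ as time.
Equation \eqref{transport} then says that $n_j$ is the density of particles with speed $j$, and that particles only slow down.
To make this precise, let $\mathcal P$ be the set of concave piecewise linear functions $\xi:[0,1]\to\ZR$ with slopes in $\{0,1,\dots,k-1\}$.
We call them {\bf paths}. They form a closed subset of $C([0,1])$.

\begin{lemma}
\label{particles}
There is a finite Borel measure $\Pi$ on $\mathcal P$ with the following properties.
\begin{enumerate}
    \item $\Pi\{\xi(0)\leq y\}=\Phi(y,0)$ for all $y$.
    \item $\Pi\{\xi(1)<1\}\leq\Phi(1,1)-\si(1)$.
    \item For $1\leq j<k$ and Borel $\psi\geq0$,
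    \begin{equation}
    \label{occupation}
        \int\!\!\int_0^1\psi(\xi(\tau),\tau)\Id_{\xi'(\tau)=j}\,d\tau\,d\Pi=\int_0^1\!\!\int\psi\, n_j\,dy\,d\tau.
    \end{equation}
    For $j=0$, the left side is at least the right side.
\end{enumerate}
\end{lemma}

\begin{proof}
Use the notation in the proof of Lemma \ref{trace}, with $\bw=0$.
The positive functions $\tilde n_j=n_j^{\e,0}+\e e^{-(y-j\tau)^2}$, $j<k$, also solve \eqref{transport}.
Consider the following Markov process for $0\leq\tau\leq1$.
A particle in state $j$ moves with speed $j$, jumps to state $i<j$ at rate $(j-i)r_{ij}^{\e,0}/\tilde n_j$, and jumps at rate $r_{jk}^{\e,0}/\tilde n_j$ to an extra state in which it stays put forever.
The rates are continuous and bounded.
Start the process from the densities $\tilde n_j(\cdot,0)$.
Its forward equation is a triangular linear transport system, which has a unique solution, and \eqref{transport} says that $(\tilde n_j)$ is this solution.
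So the density in state $j$ is $\tilde n_j$ at all times.

Let $\Pi^\e$ be the resulting measure on $\mathcal P$.
These measures have bounded mass and are tight.
Let $\Pi$ be a weak limit along a subsequence of the sequence that defines the $n_j$.
If paths converge uniformly, their slopes converge almost everywhere, by concavity.
So for continuous compactly supported $\psi$ the inner integral in \eqref{occupation} is continuous on $\mathcal P$, and (3) follows.

Since $\sum_{j<k}n_j^{\e,0}=\partial_y(E^\e\circ p)$ and $\Phi(y,0)=0$ for $y\leq0$, we get (1).
For the same reason, $\Pi\{\xi(1)\geq1\}\geq\Phi(\infty,1)-\Phi(1,1)$.
The total mass of $\Pi$ is $\Phi(\infty,0)=\Phi(\infty,1)-\si(1)$, which gives (2).
\end{proof}

It remains to show that many particles stop before they reach $y=1$.

\begin{proposition}
\label{count}
Let $0<u\leq1$ and $v>0$.
Suppose $\Phi(y,0)\geq vy$ and $\si(\tau)\geq u\tau$ for all $y,\tau\in[0,1]$. Then
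\begin{equation}
    \Phi(1,1)-\si(1)\geq g_k(u,v).
\end{equation}
\end{proposition}

\begin{proof}
Suppose $\Phi(1,1)-\si(1)<\ga<g_k(u,v)$.
Let $\nu$ be the distribution of $\xi(1)$ under $\Pi$.
The function $\nu([0,y))-\ga y$ is lower semicontinuous, vanishes at $0$, and is negative at $1$.
Let $x\in(0,1]$ be a point where it attains its minimum on $[0,1]$. Then
\begin{equation}
\label{sparse}
    \nu([y,x))\leq\ga(x-y),\qquad0\leq y\leq x.
\end{equation}
Let $\Pi'$ be the restriction of $\Pi$ to the paths with $\xi(0)<x\leq\xi(1)$.
These paths have slope at least $1$ until they reach $x$.
Put $U(y)=\Pi'\{\xi(0)\leq y\}$. This function is Lipschitz by Lemma \ref{particles}(1), and
\begin{equation}
\label{many}
    U(x)\geq(v-\ga)x>0.
\end{equation}
We will contradict \eqref{many}.

Let $m$ be the minimum of $1$ and the density of the absolutely continuous part of $\nu$.
A path with slope $0$ never moves again, so $n_0(y,\tau)\leq m(y)$ almost everywhere in $(0,1)^2$ by Lemma \ref{particles}(3).
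Iterating Proposition \ref{local} and using $q\geq\si'$, we get, almost everywhere in $(0,1)^2$ and for $1\leq j<k$,
\begin{equation}
\label{constraint}
    n_j(y,\tau)>0\text{ and }\si'(\tau)>0\quad\Longrightarrow\quad m(y)\geq\min\{n_j(y,\tau)+\si'(\tau),\,1\}.
\end{equation}
In particular, by \eqref{occupation}, $\Pi'$-almost every path satisfies $m(\xi(\tau))\geq\si'(\tau)$ for almost all $\tau$ with $\xi(\tau)<x$.
For such a path,
\begin{equation}
\label{action}
    \int_{\xi(\tau_1)}^{\xi(\tau_2)}m\geq\int_{\tau_1}^{\tau_2}\xi'\si'\qquad\text{if $\tau_1\leq\tau_2$ and $\xi(\tau_2)\leq x$}.
\end{equation}
Also, the hypothesis on $\si$ and the layer-cake formula give
\begin{equation}
\label{layer}
    \int_0^{\tau}w\si'\geq u\int_0^{\tau}w\qquad\text{for non-increasing $w\geq0$ and $\tau\leq1$}.
\end{equation}

Let $\Lambda(y)=\int_0^y(m-u)$.
Let $S\subset[0,x]$ be the support of $dU$, and let $N$ be the support of Lebesgue measure restricted to $\{m<1\}\cap[0,x]$.
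Both sets are closed, and $x\in N$ by \eqref{sparse}, since $\ga<1$.
We claim three inequalities:
\begin{align}
\label{B1}
    &\Lambda(z)\geq\Lambda(y)&&\text{if }y\in S,\ y\leq z\leq x;\\
\label{B2}
    &U'\leq(k-1)(m-u)_+&&\text{a.e. on }\{m<1\}\cap(0,x);
\end{align}
and, if $z\in N$ and $0\leq y\leq z\leq z'\leq x$,
\begin{equation}
\label{B3}
    U(z)-U(y)\leq(k-1)\big[(1-u)(z-y)+\Lambda(z')-\Lambda(z)\big]_+.
\end{equation}

\smallskip

For \eqref{B1}, apply \eqref{action} and \eqref{layer} to paths that start arbitrarily close to $y$.

For \eqref{B2}, note that $\{\si'\geq u\}$ has positive measure in every neighborhood of $0$.
For almost every $\tau$ in this set, the distribution of $\xi(\tau)$ under $\Pi'$ has density at most $\sum_{1\leq j<k}n_j(\cdot,\tau)$ on $(0,x)$.
By \eqref{constraint}, this is at most $(k-1)(m-u)_+$ on $\{m<1\}$, and it is at most $k-1$ elsewhere.
Let $\tau\to0$.

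For \eqref{B3}, by continuity it suffices to treat almost every $z\in(0,x)$ with $m(z)<1$.
Let $B$ be the quantity in brackets.
Change variables from $\tau$ to $\xi(\tau)$ in \eqref{occupation}.
For almost every $z$, we see that $\Pi'$-almost no path has a corner at position $z$, and that the times at which paths cross $z$ with slope $j$ have density at most $jn_j(z,\tau)$.
Since $m(z)<1$, \eqref{constraint} bounds this density by $j(1-\si'(\tau))$.

Consider a path satisfying \eqref{action} that starts in $[y,z]$ and crosses $z$ at time $\tau$ with slope $j$.
By concavity, $c:=z-j\tau\geq y$.
Replace the part of the path before time $\tau$ by its tangent line.
The new path is concave and starts at $c$.
Apply \eqref{layer} to its slope, up to the time when it reaches $z'$, and apply \eqref{action} after time $\tau$. This gives
\[
    u(z'-c)\leq j\si(\tau)+\int_z^{z'}m.
\]
Since $j\tau=z-c$, it follows that
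\[
    j(\tau-\si(\tau))\leq(1-u)(z-c)+\Lambda(z')-\Lambda(z)\leq B.
\]
The integral of $j(1-\si')$ over the set of $\tau$ satisfying this inequality is at most $B_+$.
Summing over $1\leq j<k$ proves \eqref{B3}.

\smallskip

Now let $W=U/(k-1)-\Lambda$ and $y_0=\min S$. We will show that
\begin{equation}
\label{W}
    W(x)\leq W(y_0).
\end{equation}
First, $W'\leq0$ almost everywhere on $S\cap N$.
Where $m<1$, this follows from \eqref{B2}, since \eqref{B1} gives $m\geq u$ almost everywhere on $S$.
Where $m=1$, it follows from \eqref{B3} with $z'=z$ and $y\uparrow z$.

Suppose \eqref{W} fails.
The Lipschitz function $W$ maps null sets, and the set $\{W'=0\}$, to null sets.
So we can choose $\la\in(W(y_0),W(x))$ such that $W'$ exists and is negative at every point of $S\cap N\cap\{W=\la\}$.
Let $z'$ be the first point of $N\cap[y_0,x]$ with $W(z')\geq\la$.
Define successively
\begin{align*}
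    b&=\max(S\cap[y_0,z']),&z&=\min(N\cap[b,z']),\\
    a&=\sup\big(\{y_0\}\cup(N\cap[y_0,b))\big),&y&=\min(S\cap[a,b]).
\end{align*}
Then $a\leq y\leq b\leq z\leq z'$, and $m=1$ almost everywhere on $[a,z]$.
The function $U$ is constant on $[a,y]$ and on $[z,z']$.
The bracket in \eqref{B3} therefore equals $\Lambda(z')-\Lambda(y)$, which is nonnegative by \eqref{B1}.
Since $\Lambda(y)\geq\Lambda(a)$,
\[
    U(z')-U(a)\leq(k-1)(\Lambda(z')-\Lambda(a)).
\]
Thus $W(a)\geq W(z')\geq\la$.
So $a\neq y_0$, hence $a\in N$, and the choice of $z'$ forces $a=b=z'$.
This means that $z'\in S\cap N$, and that $z'$ is a limit from the left of points of $N\cap[y_0,x]$.
At these points $W<\la$.
Hence $W(z')=\la$ and $W'(z')$ cannot be negative, contrary to the choice of $\la$.
This proves \eqref{W}.

Since $U(y_0)=0$, we conclude from \eqref{many}, \eqref{W} and \eqref{sparse} that
\[
    (v-\ga)x\leq(k-1)(\Lambda(x)-\Lambda(y_0))\leq(k-1)(\ga-u)_+\,x.
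\]
This is impossible, because $\ga<v$ and $k\ga<v+(k-1)u$.
\end{proof}

\medskip

\begin{proof}[Proof of Theorem \ref{discrete}]
Apply Lemma \ref{limit} to $X=\{(f,t):f\in P,\ t\in T(f)\}$, along any subsequence.
Note that $\#P=\de^{-v+o(1)}$ and $\#X=\de^{-u-v+o(1)}$.
By \eqref{transversal}, the curves in a $p(y,0)$-cell lie in a ball of radius $O(\de^y)$, so $\Phi(y,0)\geq vy$ for $0\leq y\leq1$.
A $(1,\dots,1;\tau)$-cell involves $O(1)$ curves, so it has $\lesssim\de^{u\tau-u}$ elements.
Thus $E(1,\dots,1;\tau)\geq v+u\tau$, while $E(1,\dots,1;0)\leq v$.
Hence $\si(\tau)\geq u\tau$ for $0\leq\tau\leq1$, and Proposition \ref{count} gives $\Phi(1,1)\geq u+g_k(u,v)$.
Finally, the pairs with $(t,f(t))$ in a given $\de$-square lie in $O(1)$ $p(1,1)$-cells.
\end{proof}

For the passage to Hausdorff dimension we use the discrete Frostman lemma \cite[Proposition A.1]{FO}: a bounded set in Euclidean space whose $s$-dimensional Hausdorff content is $\gtrsim|\log\de|^{-2}$ contains a $(\de,s)$-set.

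\begin{proof}[Proof of Theorem \ref{main}]
The case $v=0$ is trivial. Suppose $v>0$ and the theorem fails.
Decrease $u$ and $v$ slightly and pass to a subfamily.
We may then assume that $\cF$ has positive $v$-dimensional content, that the sets $T_f=\{t\in[0,1):(t,f(t))\in F\}$ have $u$-dimensional content bounded below, and that $\dim F<u+\ga$ for some $\ga<g_k(u,v)$.

Cover $F$ by arbitrarily small dyadic squares, using at most $\de^{-u-\ga}$ squares of each side length $\de$.
By countable subadditivity of content, for each $f$ there is a $\de$ such that the squares of side $\de$ cover the graph of $f$ over a subset of $T_f$ of content $\gtrsim|\log\de|^{-2}$.
For the same reason, a single $\de$ works for a set of $f$ of content $\gtrsim|\log\de|^{-2}$.
The discrete Frostman lemma now produces sets $P$ and $T(f)$ that contradict Theorem \ref{discrete}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-proj}]
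Suppose \eqref{exceptional} fails.
Then there are $s'<s$, $0<v<\dim A$ and $u>0$ with $s'<g_k(u,v)$, such that $\Theta=\{t\in[0,1):\dim(A\cdot\omega(t))<s'\}$ has positive $u$-dimensional content.
Let $\nu$ be a $v$-Frostman probability measure on a compact subset of $A$.
For each $t\in\Theta$, cover $A\cdot\omega(t)$ by arbitrarily small dyadic intervals, using at most $\de^{-s'}$ of each length $\de$.
Pigeonholing as above, we find $\de$ and a $(\de,u)$-set $T\subset\Theta$ such that, for each $t\in T$, the intervals of length $\de$ contain $z\cdot\omega(t)$ for a set of $z$ of $\nu$-measure $\gtrsim|\log\de|^{-2}$.
By Fubini's theorem, a set of $z$ of $\nu$-measure $\gtrsim|\log\de|^{-2}$ has this property for $\gtrsim|\log\de|^{-2}\#T$ values of $t$.
This set contains a $(\de,v)$-set.
The functions $t\mapsto z\cdot\omega(t)$, for $z$ in a ball, form a $k$-transversal family, and the points $(t,z\cdot\omega(t))$ just obtained are covered by $\lesssim\de^{-u-s'}$ squares of side $\de$.
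This contradicts Theorem \ref{discrete}.
\end{proof}

\bigskip

\section{Proof of Theorem \ref{tangency}}

Let $d=l(l+1)/2$.
If the theorem fails, there is a sequence of counterexamples with $\de\to0$ and $\eta=o(1)$.
Since $\#\cR\lesssim\de^{-l-1}$, we have $\#P/\mu\leq\de^{-O(1)}$ in each of them.
So, after pigeonholing and increasing $\mu$, we may assume $\mu\leq\#P(R)\leq2\mu$ for all $R$.
Fix an integer $k\geq\max\{2l,4/\e\}$.
Pigeonholing again, we may assume that all the points $t_R$ lie in one interval of length $\de^{1/k}$, and that
\begin{equation}
\label{counter}
    \#\cR\geq\de^{-\e/2}(\#P/\mu)^{1+1/d}.
\end{equation}

Let $\tilde f$ be the Taylor polynomial of $f$ of degree $k-1$ at a fixed point of this interval.
These polynomials lie in a fixed $k$-transversal family.
On the interval, $|f^{(i)}-\tilde f^{(i)}|\lesssim\de^{1-i/k}$.
This is at most $\de^{1-i/l}$ for $i<l$, and at most $\de^{1/2}$ for $i=l$.
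Let $X$ be the configuration that has one element $(\tilde f,t_R)$ for each $R\in\cR$ and $f\in P(R)$.
Apply Lemma \ref{limit}, so that now $\#X=\de^{o(1)}\mu\,\#\cR$.
We regard $f$ and $R$ as random variables on $X$.

For $0\leq c\leq1/(10l)$, let $\br_c\in\Om$ be the point with $\tau=1/l$, with $a_i=1-i/l$ for $i<l$, with $a_l=c$, and with $a_i=0$ for $i>l$.
Put $\beta(c)=E(\br_c)$.
The rectangle $R$ determines the $\br_0$-cell up to $O(1)$ choices, and $(f,t_R)$ determines the element of $X$.
Since $\si(1/l)\log(1/\de)$ is at least $H(t_R\mid f)\geq\log(\#X/\#P)$ up to an error $o(\log(1/\de))$, we get
\begin{equation}
\label{translate}
    \de^{-\beta(0)+o(1)}\leq\#\cR,\qquad \frac{\mu\,\#\cR}{\#P}\leq\de^{-\si(1/l)+o(1)}.
\end{equation}
By \eqref{broad}, at most $\de^{\kappa c-o(1)}\mu$ elements of $X$ share a rectangle and an $\br_c$-cell.
So $H(Q_{\br_c}\mid R)\geq(\kappa c-o(1))\log(1/\de)$, and therefore $\beta(c)-\beta(0)\geq\kappa c$.
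Thus, for every small $c_0>0$, the set of $c\in(0,c_0)$ with $\beta'(c)>0$ has positive measure.

Let $0<c<c_0$ and $2c_0<\tau<1/l-c_0$.
Let $\bz$ be the point obtained by clipping $p(c+l\tau,\tau)$.
Then $\bz\leq\br_c$, the two points have the same $l$th coordinate, and $\bz+he_l\in\Om$ for small $h>0$.
By \eqref{submodular},
\[
    E(\bz+he_l)-E(\bz)\geq\beta(c+h)-\beta(c).
\]
The point $\bz+he_l$ is obtained by clipping $p(c+l\tau,\tau)+h(e_l+\dots+e_{k-1})$.
Also, $n_i(c+l\tau,\tau)=0$ for $l<i<k$, because $c<\tau$.
So Lemma \ref{trace} gives $n_l(c+l\tau,\tau)\geq\beta'(c)$ for almost all such $(c,\tau)$.

Fix a typical $c\in(0,c_0)$ with $\beta'(c)>0$.
By Proposition \ref{local}, we have $n_j\geq q$ for all $j<l$ at almost every point of the segment $y=c+l\tau$, $2c_0<\tau<1/l-c_0$.
By \eqref{linear}, on this segment
\[
    \frac{d}{d\tau}\Phi(c+l\tau,\tau)=q+\sum_{j<l}(l-j)n_j\geq(1+d)q\geq(1+d)\si'(\tau).
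\]
Integrating gives $\beta(c)\geq(1+d)(\si(1/l)-3c_0)$.
Letting $c_0\to0$, we get $\beta(0)\geq(1+d)\si(1/l)$.
By \eqref{translate}, this means that
\[
    (\mu\,\#\cR/\#P)^{1+d}\leq\de^{-o(1)}\#\cR,
\]
which contradicts \eqref{counter}. This proves Theorem \ref{tangency}. \qed

\bigskip

\section{An explanation for Lemma \ref{trace}}

This section is informal and is not used in the proofs.

Take $k=3$.
In the space of parabolas, a $p(1,1/2)$-cell is a $\de\times\de^{1/2}\times1$ plank tangent to a cone.
These are the wave packets that correspond to cross-sections of regulus strips in \cite{Wu}.
Inside a single plank, the next digits of $f(t)$, $f'(t)$ and $f''(t)$ can be related in a complicated way, and the problem is as hard as the original one.

Lemma \ref{trace} says that this does not happen in a plank of typical shape.
A relation between the digits of $f^{(i)}$ and $f^{(j)}$, for $i<j$, appears in \eqref{transport} as a particle slowing from speed $j$ to speed $i$.
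Each particle can do this only finitely many times, which is the content of \eqref{finite-loss}.
So at almost every $(y,\tau)$ the digits are independent.
We may then freeze the higher derivatives at no cost, and the curves become the lines \eqref{line}.

\smallskip

The proof of Theorem \ref{tangency} only uses $n_{j-1}\geq q$.
The proof of Theorem \ref{main} only uses $n_0\geq\min\{n_j+q,1\}$, whereas Proposition \ref{local} gives $n_0\geq\min\{n_j+jq,1\}$.
For this reason, we do not claim that the middle term in Theorem \ref{main} is sharp when $k\geq3$.
Determining the sharp exponent there requires a finer count than Proposition \ref{count}.

\bigskip

\end{document}
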